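```latex
\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[totalwidth=160mm,totalheight=247mm]{geometry}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\mcB}{\mathcal B}
\newcommand{\mcC}{\mathcal C}
\newcommand{\mcM}{\mathcal M}
\newcommand{\mcO}{\mathcal O}
\newcommand{\mcR}{\mathcal R}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{rema}[theo]{Remark}

\title{\textbf{Strongly convergent memoryless continued fraction\\
algorithms exist in every dimension}}
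\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in every dimension there is a memoryless continued fraction
algorithm, using finitely many nonnegative unimodular matrices, that converges
strongly at every vector with rationally independent entries. A second
construction gives ergodic algorithms whose second Lyapunov exponent is negative
and whose approximation exponent is arbitrarily close to Dirichlet's. As a
consequence, finitely many substitutions on $d+1$ letters suffice to code almost
every translation of the $d$-dimensional torus.
\end{abstract}

\section{Introduction}

\paragraph{Substitutions and continued fractions}
Every irrational rotation of the circle is coded by a Sturmian sequence. All
these sequences are generated by two substitutions, composed in the order
dictated by the Euclidean algorithm. Since the work of Rauzy \cite{Rau82}, a
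central aim in the study of substitutions has been to obtain the same picture for
the translations of $\bbT^d$.

The substitutions of Arnoux and Rauzy \cite{AR91} were the first candidates.
Berth\'e, Jolivet and Siegel \cite{BJS12} showed that their primitive finite
products have pure discrete spectrum, and almost all infinite products were
treated in \cite{BST19}. But the corresponding translation vectors form a set of
measure zero. To reach almost all translations one must turn, as proposed in
\cite{BJS12}, to the substitutions of a continued fraction algorithm defined on
the whole simplex. This was done by Berth\'e, Steiner and Thuswaldner
\cite{BST23} and by Pytheas Fogg and No\^us \cite{PFN20}. The theory of
\cite{BST23} works in any dimension, provided that it is supplied with an
algorithm whose second Lyapunov exponent is negative.

\paragraph{Strong convergence}
The classical algorithms, such as those of Jacobi--Perron, Brun and Selmer, are
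\emph{memoryless}. To a nonnegative vector $x\in\bbR^{d+1}$ they assign a
nonnegative unimodular matrix $A(x)$, and they start again from
$Tx=A(x)^{-1}x$. The columns of
\[
A_n(x)=A(x)A(Tx)\cdots A(T^{n-1}x)
\]
are the \emph{convergents} of $x$. The algorithm is \emph{strongly convergent} at
$x$ if their distance to the line $\bbR x$ tends to $0$. For $d=1$ this is the
property $q_n\alpha-p_n\to0$ of ordinary continued fractions. We refer to
\cite{Bre81,Sch00} for the history of the subject, and to \cite{Lag93} for the
link with Lyapunov exponents.

Strong convergence almost everywhere is known for several algorithms when $d=2$
\cite{FIKO96,BG01}, and by computer-assisted proofs when $d=3$
\cite{Har02,BST21}. The experiments of \cite{BST21} indicate that all the
classical algorithms lose this property in high dimension. The authors of that
paper point out that they know no memoryless algorithm acting on a set of
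positive measure that is strongly convergent in all dimensions.

Strongly convergent algorithms of other kinds do exist, starting with that of
Ferguson and Forcade \cite{FF79}; see also \cite{Lag94}. They are recursive or
rest on lattice reduction, and they do not provide a map of the simplex with
finitely many nonnegative matrices, from which a finite set of substitutions
could be read off. In the negative direction, Grabiner \cite{Gra92} proved that
no algorithm based on Farey nets is strongly convergent everywhere, even for
$d=2$.

\paragraph{Finite algorithms}
We call a memoryless algorithm \emph{finite} if $A(x)$ is determined by the signs
of finitely many integer linear forms at $x$, as in the algorithms of Brun and
Selmer. We call it \emph{complete} if each branch of $T$ is onto. Precise
definitions are in Section~\ref{sec:def}. Our first theorem has no exceptional
set.

\begin{theo}
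\label{theo:every}
For every $d\geq1$ there are a finite algorithm and a constant $C$ such that the
following holds for every nonzero $x\in\bbR_{\geq0}^{d+1}$.
\begin{enumerate}
\item All the convergents of $x$ lie within distance $C$ of $\bbR x$.
\item If the entries of $x$ are rationally independent, the algorithm is strongly
convergent at $x$.
\item If the entries of $x$ span a $\bbQ$-vector space of dimension $r$, then
$T^nx$ has exactly $r$ nonzero entries for all large $n$. The rows of
$A_n(x)^{-1}$ corresponding to the zero entries then form a basis of the integer
relations among the entries of $x$.
\end{enumerate}
\end{theo}

The second theorem concerns the rate of convergence. We write
$\lambda_1\geq\dots\geq\lambda_{d+1}$ for the Lyapunov exponents.

\begin{theo}
\label{theo:pisot}
Let $d\geq2$ and $0<\varepsilon<1/d$. There is a complete finite algorithm with
an ergodic invariant probability measure, equivalent to Lebesgue measure, for
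which
\[
\lambda_2<-\Big(\frac1d-\varepsilon\Big)\lambda_1<0 .
\]
For almost every $x$ and all large $n$, every column $v$ of $A_n(x)$ satisfies
$\dist(v,\bbR x)\leq|v|^{-1/d+\varepsilon}$.
\end{theo}

The exponents have sum zero, so $\lambda_2\geq-\lambda_1/d$ for every algorithm,
and the constant $1/d$ is optimal. Theorem~\ref{theo:pisot} supplies the input
required in \cite{BST23}, with the following consequence.

\begin{coro}
\label{coro:coding}
For every $d\geq2$ there is a finite set $S$ of unimodular substitutions on $d+1$
letters such that almost every translation of $\bbT^d$ has an $S$-adic bounded
natural coding, whose directive sequence is produced by a complete finite
algorithm. These $S$-adic systems have pure discrete spectrum.
\end{coro}

\paragraph{Our methods}
A memoryless algorithm does not know the errors of its current convergents, so
each step has to be safe whatever these errors are. It cannot contract all of
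them at each step, since near a rational hyperplane of small height every basis
of bounded size has a vector far from $\bbR x$. To prove
Theorem~\ref{theo:every} we allow the $k$-th convergent an error proportional to
$\rho_k$, where $\rho_1\ll\dots\ll\rho_{d+1}$. The vectors that cannot be made
accurate are then chosen in echelon form and moved up by one position. There is
always a position available, because $x$ itself gives a linear relation among the
errors. This is the main new idea of the article
(Proposition~\ref{prop:renewal}). Compactness then produces a finite algorithm,
except near the vertices of the simplex, where plain subtractions are used.

For Theorem~\ref{theo:pisot} we pack most of the simplex with small, well-shaped
unimodular simplices, and we fill the gaps with unimodular simplices of
polynomially bounded height. Inserting this tiling into one branch of Brun's
algorithm gives control of the invariant measure.

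Several ingredients come from elsewhere. Choosing a pivot with geometric weights
recalls the exchange rule of the integer relation algorithms of
\cite{HJLS89,FBA99}. Lemma~\ref{lemm:thin}, for which we claim no novelty, is an
induction in the spirit of \cite{FF79}. Lemma~\ref{lemm:cut} is a quantitative
form of a subdivision procedure of De Concini and Procesi \cite{DCP85}.

Our algorithms are not given by short formulas, and we make no attempt to keep
the number of branches small. The two theorems use different algorithms, and we
do not know whether one algorithm can satisfy both.

\paragraph{Outline of the paper}
Section~\ref{sec:def} fixes notation and recalls the results that we use. In
Section~\ref{sec:cov} we construct coverings and tilings by unimodular cones. The
two algorithms are assembled from them in Section~\ref{sec:main}, which ends with
the dynamical consequences.

\section{Definitions and preliminary results}
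\label{sec:def}

Throughout, $N=d+1$ and $e_1,\dots,e_N$ is the canonical basis of $\bbR^N$.
Distances are measured in the norm $|v|=\sum_k|v_k|$, and
$\|M\|=\max_k|Me_k|$ is the associated operator norm. The \emph{support} of a
vector is the set of indices of its nonzero entries.

\subsection{Finite algorithms}

Let $\mcC=\bbR_{\geq0}^N\setminus\{0\}$ and $\Delta=\{x\in\mcC:|x|=1\}$. We
normalize Lebesgue measure on the affine hull of $\Delta$ by $\Leb(\Delta)=1$.
Let $\mcM$ be the monoid of nonnegative integer $N\times N$ matrices of
determinant $\pm1$. For $M\in\mcM$ put $\Delta_M=\Delta\cap M\mcC$. The map
$y\mapsto My/|My|$ sends $\Delta$ onto $\Delta_M$, with Jacobian $|My|^{-N}$.

\begin{defi}[Finite algorithm]
A \emph{finite algorithm} is a map $A:\mcC\to\mcM$ such that $x\in A(x)\mcC$ for
every $x$, and such that $A(x)$ depends only on the signs ($+$, $0$ or $-$) taken
at $x$ by a fixed finite set of integer linear forms.
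\end{defi}

We define $T:\mcC\to\mcC$ and $A_n$ as in the introduction, so that
$x=A_n(x)T^nx$. Invariant measures and periodic points refer to the map
$x\mapsto Tx/|Tx|$ of $\Delta$.

\begin{defi}[Packing, tiling]
A \emph{packing} is a finite subset of $\mcM$ whose simplices $\Delta_M$ have
disjoint interiors. It is a \emph{tiling} if these simplices cover $\Delta$. A
finite algorithm is \emph{complete} if its values form a tiling.
\end{defi}

Every tiling defines a complete finite algorithm: order its elements, and let
$A(x)$ be the first $M$ with $x\in M\mcC$.

\subsection{Errors and Lyapunov exponents}

For an invertible matrix $M$, let
\[
D(x,M)=\max_k\,\dist(Me_k,\bbR x).
\]
This is the norm of the map $\bbR^N/\bbR M^{-1}x\to\bbR^N/\bbR x$ induced by $M$.
Hence
\begin{equation}
\label{eq:sub}
D(x,MM')\leq D(x,M)\,D(M^{-1}x,M'),\qquad D(x,M)\leq\|M\|.
\end{equation}
Let $\nu$ be an ergodic invariant probability measure of an algorithm. The
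Lyapunov exponents are those of the cocycle ${}^{\rm t}A_n$. By the subadditive
ergodic theorem, for $\nu$-almost every $x$,
\begin{equation}
\label{eq:kingman}
\gamma:=\lim_{n\to\infty}\frac1n\log D(x,A_n(x))
=\inf_{n\geq1}\frac1n\int\log D(y,A_n(y))\,d\nu(y),
\end{equation}
and the same formula with $\|A_n\|$ in place of $D$ gives $\lambda_1$. By duality,
$D(x,M)$ is the norm of the restriction of ${}^{\rm t}M$ to the hyperplane
$x^\perp$. It therefore bounds the second singular value of $M$ up to a constant
factor, so that $\lambda_2\leq\gamma$. In particular, $\gamma<0$ implies the
\emph{Pisot condition} $\lambda_1>0>\lambda_2$.

\begin{rema}
\label{rema:pisot}
Suppose that $M\in\mcM$ has an eigenvector $x\in\mcC$ with $D(x,M^n)\to0$. Then
$M$ is \emph{Pisot irreducible}, that is, its characteristic polynomial is the
minimal polynomial of a Pisot number. Indeed, all the other eigenvalues have
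modulus less than $1$, whereas every nonconstant monic integer factor of this
polynomial has constant term $\pm1$.
\end{rema}

\subsection{Thin bases}

Let $\Gamma$ be a lattice in a normed real vector space $V$ of dimension $k$. We
call $u\in V$ \emph{generic} if it lies in no proper subspace spanned by vectors
of $\Gamma$. By Kronecker's theorem, $\{tu:t\geq t_0\}$ is then dense in
$V/\Gamma$ for every $t_0$.

\begin{lemm}
\label{lemm:thin}
Let $u$ be generic and $\varepsilon>0$. There is a basis $f_1,\dots,f_k$ of
$\Gamma$ such that $u$ is a combination of the $f_i$ with positive coefficients,
and each $f_i$ is within distance $\varepsilon$ of the half-line $\bbR_{\geq0}u$.
\end{lemm}

If $k\geq2$, the half-line contains no nonzero vector of $\Gamma$, so the lengths
of the $f_i$ tend to infinity as $\varepsilon\to0$.

\begin{proof}
The case $k=1$ is trivial, and for $k=2$ one takes two consecutive convergents of
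an ordinary continued fraction. Let $k\geq3$. By Kronecker's theorem there is a
primitive $f_1\in\Gamma$ within distance $\varepsilon/2$ of some $s_1u$ with
$s_1\geq0$. Write $V=\bbR u\oplus\bbR f_1\oplus V'$.

The image $\bar u$ of $u$ in $V/\bbR f_1$ is generic for $\Gamma/\bbZ f_1$. The
induction hypothesis, with a precision $\varepsilon'$, gives a basis
$\bar f_2,\dots,\bar f_k$ with $\bar u=\sum_{i\geq2}c_i\bar f_i$ and $c_i>0$. Lift
it to vectors
\[
f_i=s_iu+t_if_1+w_i\in\Gamma,\qquad -1\leq t_i<0,\quad w_i\in V'.
\]
Then $f_1,\dots,f_k$ is a basis of $\Gamma$. Since $\sum c_is_i=1$ and
$\sum c_iw_i=0$, we have $u=\sum c_if_i-(\sum c_it_i)f_1$, where the sums are over
$i\geq2$, and all these coefficients are positive. As $\varepsilon'\to0$ we have
$w_i\to0$ and $s_i\to+\infty$. So for small $\varepsilon'$, the vector $f_i$ is
within distance $\varepsilon$ of $(s_i+t_is_1)u\in\bbR_{\geq0}u$.
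\end{proof}

\subsection{$S$-adic systems and spectrum}

The \emph{incidence matrix} of a substitution $\sigma$ on $\{1,\dots,N\}$ has as
$(i,j)$ entry the number of occurrences of $i$ in $\sigma(j)$. Let
$\sigma_0,\sigma_1,\dots$ belong to a set $S$ of substitutions. The \emph{$S$-adic
system} with this directive sequence is the subshift of the sequences all of
whose factors occur in words $\sigma_0\cdots\sigma_n(j)$. It is a \emph{bounded
natural coding} of a translation of $\bbT^d$ if it codes that translation with
respect to a division of a bounded fundamental domain into $N$ pieces, each of
which is moved by a single vector of $\bbR^d$; see \cite{BST23} for the details.

We use the acceleration theorem of \cite[Section~3]{BST23} in the following
special case. It is needed only for Corollary~\ref{coro:coding}.

\begin{theo}[\cite{BST23}]
\label{theo:BST}
Let $A$ be a complete finite algorithm that satisfies the Pisot condition for an
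ergodic invariant probability measure equivalent to $\Leb$. Suppose that one of
its matrices is positive and Pisot irreducible. Then there are $k\geq1$ and, for
each value $M$ of $A_k$, a substitution $\sigma_M$ with incidence matrix $M$, with
the following property. For almost every $x\in\Delta$, the system with directive
sequence $(\sigma_{A_k(T^{kn}x)})_{n\geq0}$ is a bounded natural coding of the
translation by $(x_1,\dots,x_d)$ on $\bbT^d$, and it has pure discrete spectrum.
\end{theo}

The general statement assumes that $T$ sends null sets to null sets and that there
is a periodic Pisot point with positive range. Here the first condition is clear.
The Perron eigenvector of the positive Pisot matrix is a fixed point, and it has
positive range because all the branches are onto.

\section{Coverings and tilings by unimodular cones}
\label{sec:cov}

Section~\ref{subsec:renewal} provides the matrices used for
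Theorem~\ref{theo:every}. The other three subsections prepare the proof of
Theorem~\ref{theo:pisot}.

\subsection{Renewal matrices}
\label{subsec:renewal}

We fix the weights $\rho_k=(6N)^k$ and put
\[
|v|_\rho=\sum_k\rho_k|v_k|,\qquad [v]_x=\min_{t\in\bbR}|v-tx|_\rho .
\]

\begin{prop}
\label{prop:renewal}
Let $u\in\Delta$ have support $F$, with $\#F\geq2$. There are a neighbourhood $U$
of $u$ in $\Delta$ and finitely many matrices of $\mcM$ whose simplices cover $U$,
such that for each of these matrices $M$ and each $x\in U$:
\begin{enumerate}
\item[(a)] $x_k>0$ for $k\in F$;
\item[(b)] $Me_k=e_k$ for $k\notin F$, and $Me_k$ has support $F$ for $k\in F$;
\item[(c)] $[Me_k]_x<\rho_k/(2N)$ for $k\in F$.
\end{enumerate}
\end{prop}

We say that such a matrix \emph{renews} the indices in $F$.

\begin{proof}
Let $L\subseteq\bbR^F$ be the smallest rational subspace containing $u$. Then $u$
is generic for the lattice $\Gamma=L\cap\bbZ^F$. For $i\in F$ let
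\[
L_i^-=L+\operatorname{span}\{e_k:k\in F,\ k<i\},\qquad L_i=L_i^-+\bbR e_i ,
\]
and call $i$ a \emph{jump} if $L_i\neq L_i^-$. There are $\#F-\dim L$ jumps. The
largest element of $F$ is not a jump, because $u\in L$ has a nonzero entry there.
So every jump $i$ has a successor $i^+$ in $F$.

Let $i$ be a jump. The group $(L_i\cap\bbZ^F)/(L_i^-\cap\bbZ^F)$ is infinite
cyclic, and the class of $e_i$ in it is nonzero. It is therefore generated by the
class of an integer vector
\[
b_i=l_i+\sum_{k\in F,\ k\leq i}c_ke_k,\qquad l_i\in L,\quad 0<c_i\leq1 .
\]
Subtracting integer multiples of the $e_k$ with $k<i$, we may assume that
$|c_k|\leq1$ for all $k$. Then $|b_i-l_i|_\rho<2\rho_i$.

By Kronecker's theorem, each of the cosets $\pm l_i+\Gamma$ contains vectors
arbitrarily close to points $tu$ with $t$ arbitrarily large. Hence there are
vectors $b_i^+\in b_i+\Gamma$ and $b_i^-\in-b_i+\Gamma$ whose entries indexed by
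$F$ are positive, and such that
\[
[b_i^\pm]_u<3\rho_i\leq\frac{\rho_{i^+}}{2N}.
\]
By Lemma~\ref{lemm:thin} there is a basis $(f_j)$ of $\Gamma$ in which $u$ has
positive coordinates, with $[f_j]_u<\rho_1/(2N)$. We may assume that the entries
of the $f_j$ indexed by $F$ are positive. Indeed, if $\dim L=1$ then $f_1$ is a
positive multiple of $u$, and otherwise the $f_j$ can be taken arbitrarily long
and arbitrarily close to $\bbR_{\geq0}u$.

Given a sign for each jump, define $M$ as follows. For each jump $i$, the column
of index $i^+$ is $b_i^\pm$. The remaining $\dim L$ columns with index in $F$ are
the $f_j$. For $k\notin F$, the column of index $k$ is $e_k$. The $f_j$ and the
chosen $b_i^\pm$ form a basis of $\bbZ^F$, so $M\in\mcM$ and (b) holds. The strict
inequalities (a) and (c) hold at $u$, hence near $u$.

It remains to check that these matrices cover a neighbourhood of $u$. Let
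$x\in\Delta$ and let $x_F$ be its projection to $\bbR^F$. Write
$x_F\equiv\sum w_ib_i$ modulo $L$, and choose for the jump $i$ the sign of $w_i$.
Then $x_F-\sum|w_i|b_i^\pm$ belongs to $L$, and it tends to $u$ as $x\to u$. For
$x$ near $u$ it is thus a positive combination of the $f_j$, so that
$x\in M\mcC$.
\end{proof}

\begin{exam}
Let $N=3$ and $u=\frac13(1,1,1)$. The jumps are $1$ and $2$, with $b_1=e_1$ and
$b_2=e_2$. One can take $(1,1,1)$ as first column, $(2,1,1)$ or $(1,2,2)$ as
second column, and $(1,2,1)$ or $(2,1,2)$ as third column. Their seminorms
$[\,\cdot\,]_u$ are at most $0$, $\rho_1$ and $\rho_2$. With equal weights,
Condition (c) would be impossible, since every integer vector outside $\bbR u$ is
at distance at least $1$ from this line.
\end{exam}

\subsection{Round simplices}

\begin{prop}
\label{prop:round}
For every $\eta>0$ there is $K$ with the following property. For every
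sufficiently large $Q$, there is a packing whose simplices have total measure at
least $1-\eta$, and whose matrices satisfy
\begin{equation}
\label{eq:round}
Q/K\leq|Me_k|\leq KQ\quad(1\leq k\leq N),\qquad
D(x,M)\leq KQ^{-1/d}\quad(x\in\Delta_M).
\end{equation}
\end{prop}

\begin{proof}
Let $h(v)$ be the sum of the entries of $v$. For $x\in\Delta$ and $q\geq1$,
consider the lattice
\[
\Gamma_{x,q}=\big\{\big(h(v)/q,\ q^{1/d}(v-h(v)x)\big):v\in\bbZ^N\big\}
\subseteq\bbR\times\ker h .
\]
Its covolume does not depend on $x$ or $q$. Given $0<\theta<1$, call $x$
\emph{$q$-good} if no nonzero vector of $\Gamma_{x,q}$ has both components of norm
at most $\theta$.

If $x$ is not $q$-good, there is $v\in\bbZ^N$ with $1\leq h(v)\leq\theta q$ and
$|x-v/h(v)|\leq\theta q^{-1/d}/h(v)$. For each value $n$ of $h(v)$ there are
$O(n^d)$ possible vectors $v$. So the points that are not $q$-good have measure
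$O(\theta^{d+1})$, uniformly in $q$. We fix $\theta$ so that this measure is at
most $\eta/4$.

We claim that there is $K_0$ such that every $q$-good $x$ lies in the cone spanned
by a basis $v_1,\dots,v_N$ of $\bbZ^N$ with
\[
q/K_0\leq h(v_k)\leq K_0q,\qquad |v_k-h(v_k)x|\leq K_0q^{-1/d}.
\]
Let $\Gamma$ be any lattice in $\bbR\times\ker h$. Choose a simplicial cone that
contains $(1,0)$ in its interior and is spanned by vectors of $\Gamma$ with
positive first component. Subdivide it into finitely many cones spanned by bases
of $\Gamma$, as is always possible \cite[Section~2.6]{Ful93}. If $g$ is a linear
map close to the identity, the images of these cones under $g$ still cover
$(1,0)$. They are spanned by bounded bases of $g\Gamma$ whose first components are
positive and bounded away from $0$. The claim now follows from Mahler's
compactness criterion.

Put $r=q^{-1-1/d}$. The simplex with vertices $v_k/h(v_k)$ lies within distance
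$K_0^2r$ of $x$, and its measure is $\prod_kh(v_k)^{-1}\geq K_0^{-N}r^d$. We call
it a \emph{$q$-simplex at $x$}.

We build the packing in stages $m=0,1,\dots$, with $q_m=\Lambda^mQ$ and
$r_m=q_m^{-1-1/d}$, and we stop as soon as the uncovered part of $\Delta$ has
measure at most $\eta$. At stage $m$, discard from the uncovered part the
following points.
\begin{itemize}
\item Those that are not $q_m$-good. They have measure at most $\eta/4$.
\item Those within distance $K_0^2r_m$ of $\partial\Delta$. They have measure at
most $\eta/4$ if $Q$ is large.
\item Those within distance $K_0^2r_m$ of a simplex already chosen. A simplex of
stage $l<m$ accounts for a measure $O(r_mr_l^{d-1})$, which is $O(1/\Lambda)$
times its own measure. So these points have measure at most $\eta/4$ if $\Lambda$
is large in terms of $\eta$.
\end{itemize}
A set of measure at least $\eta/4$ remains. Take a maximal $3K_0^2r_m$-separated
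subset of it, and choose a $q_m$-simplex at each of its points. These simplices
lie in $\Delta$, so their matrices belong to $\mcM$. They are disjoint from each
other and from the earlier ones. By maximality, their total measure is at least a
positive constant depending only on $d$ and $\eta$.

The number of stages is therefore bounded independently of $Q$. All the columns
have norm comparable to $Q$, and all the simplices have diameter
$O(Q^{-1-1/d})$. Since $D(x,M)\leq\|M\|\operatorname{diam}\Delta_M$ for
$x\in\Delta_M$, we obtain \eqref{eq:round}.
\end{proof}

\subsection{Completing a packing}

We need to fill the gaps of a packing with matrices that are not too large. The
proof of the next lemma is elementary and is given in Appendix~\ref{app:cut}.

\begin{lemm}
\label{lemm:cut}
Let $\ell$ be an integer linear form whose coefficients have modulus at most $H$,
where $H\geq2$. There is a tiling such that each of its matrices $M$ satisfies
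$\|M\|\leq H^{5N}$, and $\ell\geq0$ or $\ell\leq0$ on $M\mcC$.
\end{lemm}

\begin{prop}
\label{prop:fill}
There is $c=c(d)$ such that every packing by matrices of norm at most $H$, where
$H\geq2$, is contained in a tiling by matrices of norm at most $H^c$.
\end{prop}

\begin{proof}
The implied constants depend only on $d$. The facets of the given cones lie in
hyperplanes defined by integer forms of size $H^{O(1)}$. These hyperplanes cut
$\mcC$ into polyhedral cones. By Cramer's rule, the extreme rays of these cones
are spanned by integer vectors of size $H^{O(1)}$. Triangulate, without adding
rays, the cones that lie outside the packing. The uncovered region is now a union
of simplicial cones with disjoint interiors, each defined by $N$ integer forms of
size $H^{O(1)}$.

Let $\Sigma$ be one of them, defined by $\ell_1,\dots,\ell_N$. Apply
Lemma~\ref{lemm:cut} to $\ell_1$. Subdivide each resulting cone $M\mcC$ by
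applying the lemma to $\ell_2\circ M$, and so on up to $\ell_N$. We obtain a tiling
by matrices of norm $H^{O(1)}$, each of whose cones either lies in $\Sigma$ or has
interior disjoint from $\Sigma$. Keep those that lie in $\Sigma$, and do the same
for every $\Sigma$.
\end{proof}

\subsection{Hitting times for Brun's algorithm}

\begin{prop}
\label{prop:brun}
Let $d\geq2$. There is a tiling $\mcB$ containing a positive matrix $W$, with the
following property. For the algorithm defined by $\mcB$, let $\tau(z)$ be the
least $n\geq1$ such that the $n$-th matrix used at $z$ is $W$, and let $P(z)$ be
the product of the first $\tau(z)$ matrices. Then, for some $C,c>0$,
\[
\int\tau\,d\Leb<\infty,\qquad \Leb\{z:\|P(z)\|>s\}\leq Cs^{-c}\quad(s\geq1).
\]
\end{prop}

\begin{proof}
Let $\mcO=\{x\in\mcC:x_1\geq\dots\geq x_N\}$. Then $\mcO=G\mcC$, where $G\in\mcM$
has columns $e_1+\dots+e_k$. Brun's algorithm replaces $x_1$ by $x_1-x_2$ and
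sorts the entries. Its branches are labelled by the new rank $k$ of $x_1-x_2$, and
their inverses are defined on all of $\mcO$ by
\[
B_1y=(y_1+y_2,y_2,\dots,y_N),\qquad
B_ky=(y_1+y_k,y_1,\dots,y_{k-1},y_{k+1},\dots,y_N)\quad(k\geq2).
\]
Let $m=2N$. The matrices $G^{-1}B_{k_1}\cdots B_{k_m}G$ form a tiling $\mcB$. The
matrix $B_N^m$ sends $\mcO$ into its interior, so $W=G^{-1}B_N^mG$ is positive.
Conjugation by $G$ changes norms and Lebesgue measure by bounded factors, so we
may work with a uniform random point of $\mcO\cap\Delta$.

Cut its sequence of labels into blocks $1^{a-1}k$ with $k\neq1$. The length of a
block is $a=\lfloor x_1/x_2\rfloor$, where $x$ is the point at which the block
starts. In the product $M$ of the $B_k$ used so far, a block adds $a$ times the
first column to the second, and the result becomes the first column. Thus a block
multiplies $\|M\|$ by at most $a+1$, and at the end of each block the first column
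is the longest. At such a time, $\|M\|/N\leq|My|\leq\|M\|$ for
$y\in\mcO\cap\Delta$. By the Jacobian formula, the law of the current point,
conditioned on the past blocks, is within a constant factor of the uniform law.

This has two consequences. First, $a\geq s$ forces $x_2,\dots,x_N\leq1/s$, which
has conditional probability $O(s^{-d})$. Since $d\geq2$, the conditional
expectation of $a+1$ is at most a constant $C_0\geq2$. Second, the conditional
probability that each of the next $2m$ blocks is the single label $N$ is bounded
below. So the number $\kappa$ of blocks needed to complete the first such string
is a stopping time with an exponential tail.

Such a string contains $m$ labels $N$ starting just after a multiple of $m$. If
$a_1,a_2,\dots$ are the lengths of the blocks, we therefore have
$\tau\leq\sum_{i\leq\kappa}a_i$ and $\|P\|=O(\prod_{i\leq\kappa}(a_i+1))$. The sum
has expectation at most $C_0\,\mathbb E\kappa<\infty$. By Markov's inequality, the
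product exceeds $s$ with probability at most $\mathbb P(\kappa>n)+C_0^n/s$ for
every $n$. It remains to take $n=\lfloor\log s/(2\log C_0)\rfloor$.
\end{proof}

\section{Main results}
\label{sec:main}

\subsection{Strong convergence at every point}

We first define the algorithm of Theorem~\ref{theo:every}. For $i\neq j$, consider
the compact set
\[
Y_{ij}=\big\{u\in\Delta:\ u_i\leq\tfrac23,\text{ and }u_k\leq u_i,\
\rho_ku_k\leq\rho_ju_j\text{ for all }k\neq i\big\}.
\]
The support of each $u\in Y_{ij}$ contains both $i$ and $j$. Apply
Proposition~\ref{prop:renewal} at each point of $Y_{ij}$, shrink the
neighbourhoods to rational polytopes, and extract a finite cover. This gives a
finite list $\mathcal L_{ij}$ of pairs $(U,M)$ such that the sets $U\cap\Delta_M$
cover $Y_{ij}$. Every matrix in this list renews both $i$ and $j$.

Let $x\in\mcC$. If $x$ has only one nonzero entry, $A(x)$ is the identity.
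Otherwise, the \emph{leader} of $x$ is the index $i$ of its largest entry, and the
\emph{pivot} is the index $j\neq i$ for which $\rho_jx_j$ is largest. Ties are
resolved by taking the least index. There are two kinds of steps.
\begin{itemize}
\item \emph{Subtraction.} If $x_i>\frac23|x|$, replace $x_i$ by $x_i-x_j$. Thus
$A(x)e_j=e_j+e_i$, and $A(x)e_k=e_k$ for $k\neq j$.
\item \emph{Renewal.} Otherwise $x/|x|\in Y_{ij}$. Put $A(x)=M$, where $(U,M)$ is
the first pair of $\mathcal L_{ij}$ such that $x/|x|\in U\cap\Delta_M$.
\end{itemize}
This is a finite algorithm.

Fix $x\in\mcC$. Write $x(n)=T^nx$, let $J_n$ be its support, and let
$v_k(n)=A_n(x)e_k$. By Conditions (a) and (b), a step changes neither the entries
nor the columns with index outside $J_n$. In particular the sets $J_n$ decrease to
a nonempty set $J$. Let $\pi:\bbR^N\to\bbR^N/\bbR x$ be the quotient map, and let
$\delta_k(n)=\dist(v_k(n),\bbR x)$ be the norm of $\pi v_k(n)$. From
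$x=A_n(x)x(n)$ we get
\begin{equation}
\label{eq:relation}
\sum_kx_k(n)\,\pi v_k(n)=0 .
\end{equation}
Call a time $n$ \emph{fresh} if $n=0$ or if the step leading to $x(n)$ is a
renewal, and put
\[
E(n)=\max_{k\in J_n}\delta_k(n)/\rho_k .
\]
The next lemma describes what happens between two fresh times.

\begin{lemm}
\label{lemm:cycle}
Let $n$ be fresh, with $\#J_n\geq2$. Then there is a next fresh time $n'$. If
$F\subseteq J_n$ is the set renewed by the step leading to $x(n')$, then:
\begin{enumerate}
\item[(i)] $x_k(n')=x_k(n)$ and $v_k(n')=v_k(n)$ for $k\notin F$;
\item[(ii)] $\delta_k(m)\leq N\rho_kE(n)$ for $k\in J_n$ and $n\leq m<n'$;
\item[(iii)] $\delta_k(n')\leq\frac12\rho_kE(n)$ for $k\in F$;
\item[(iv)] $|x(n')|\leq|x(n)|-\frac12x_k(n)$ for $k\notin F$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $i$ and $j$ be the leader and the pivot of $x(n)$. After a subtraction, the
entry of index $i$ still exceeds the sum of the others, which are unchanged. So
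the leader, the pivot and the support stay the same. Each subtraction removes the
same positive amount $x_j(n)$, hence a renewal eventually occurs. The subtractions
change only the entry of index $i$ and the column of index $j$. Since $i,j\in F$,
this proves (i).

For (ii), only $k=j$ needs an argument. Consider a subtraction at a time $m$, which
we omit from the notation, and let $s=x_j/x_i\in(0,1)$. By \eqref{eq:relation},
\[
\pi(v_j+v_i)=(1-s)\,\pi v_j-s\sum_{k\neq i,j}\frac{x_k}{x_j}\,\pi v_k .
\]
By the choice of the pivot, each term of the last sum has norm at most
$(x_k/x_j)\rho_kE(n)\leq\rho_jE(n)$. So the bound $\delta_j\leq N\rho_jE(n)$ is
preserved, and (ii) follows by induction.

Let $m=n'-1$ and $M=A(x(m))$. If $w$ has support in $J_n$, then
\eqref{eq:relation} gives, for every real $t$,
\[
\pi\big(A_m(x)w\big)=\sum_{k\in J_n}\big(w_k-tx_k(m)\big)\,\pi v_k(m).
\]
By (ii), this vector has norm at most $NE(n)[w]_{x(m)}$. Taking $w=Me_k$ with
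$k\in F$ and using Condition (c), we obtain (iii).

Finally, $|Me_k|\geq\#F\geq2$ for $k\in F$. So the renewal at least halves the sum
of the entries indexed by $F$. These include the largest entry of $x(m)$, which is
at least $x_k(m)=x_k(n)$ for $k\notin F$. This proves (iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:every}]
We have $E(0)\leq1$. By (i) and (iii), $E$ does not increase from one fresh time
to the next. An index can leave the support only when it is renewed, and its
column never changes afterwards. Together with (ii) and (iii), this gives
$\delta_k(n)\leq N\rho_N$ for all $k$ and $n$, which is the first assertion.

We claim that $\delta_k(n)\to0$ for all $k\in J$. If $J=\{k\}$, then $x$ is a
multiple of $v_k(n)$ for large $n$, and the claim holds. Otherwise there are
infinitely many fresh times. Each $k\in J$ is renewed infinitely often. If it were
not, then by (i) the entry $x_k(n)$ would have the same positive value at all
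large fresh times, and (iv) would make $|x(n)|$ negative.

Let $n$ be a fresh time with $J_n=J$. Let $n''>n$ be a fresh time such that every
$k\in J$ is renewed between $n$ and $n''$. Applying (iii) to the last renewal of
each $k$, and (i) afterwards, we get $E(n'')\leq E(n)/2$. Hence $E$ tends to $0$
along the fresh times, and the claim follows from (ii).

Let $L$ be the smallest rational subspace containing $x$. Its dimension is $r$. If
$\ell$ is an integer form vanishing on $L$ and $k\in J$, the integers
$\ell(v_k(n))$ tend to $0$, so they vanish for large $n$. Thus the independent
vectors $v_k(n)$, $k\in J$, eventually lie in $L$, and $\#J\leq r$. For large $n$
they span a rational subspace containing $x$, so $\#J=r$.

If $r=N$, the claim is now the second assertion. In general, for large $n$, the
$N-r$ rows of $A_n(x)^{-1}$ with index outside $J$ vanish at $x$. Being rows of a
unimodular matrix, they form a basis of the group of integer relations, which has
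rank $N-r$.
\end{proof}

\begin{rema}
The construction is effective. For a given finite list of rational polytopes and
matrices, the covering property and Conditions (a)--(c) are first-order statements
about real numbers, hence decidable. An exhaustive search therefore finds suitable
lists $\mathcal L_{ij}$.
\end{rema}

\subsection{Approaching Dirichlet's exponent}

\begin{proof}[Proof of Theorem~\ref{theo:pisot}]
Let $\mcB$, $W$, $\tau$ and $P$ be as in Proposition~\ref{prop:brun}. We shall
choose first a small $\eta>0$ and then a large $Q$. The letter $C$ denotes
constants that depend only on $d$, and $C_\eta$ denotes constants that may also
depend on $\eta$, but not on $Q$.

By Proposition~\ref{prop:fill}, the packing of Proposition~\ref{prop:round} is
contained in a tiling $\mcR$ whose matrices have norm at most $Q^C$, provided that
$Q\geq K$. We call the matrices of the packing \emph{round}. Our algorithm is the
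one defined by the tiling
\[
(\mcB\setminus\{W\})\cup\{WR:R\in\mcR\}.
\]

\emph{The invariant measure.}
Consider the first return map to $\Delta_W$. We parametrize $\Delta_W$ by
$y\in\Delta$ through $x=Wy/|Wy|$. Let $R\in\mcR$ be such that $y\in\Delta_R$, and
let $z=R^{-1}y/|R^{-1}y|$. The first step sends $x$ to $z$, and the algorithm then
follows $\mcB$ until it reaches $\Delta_W$. So the return time is $\tau(z)$, and in
the coordinate $y$ the return map is the projective action of
$\widehat A(y)^{-1}$, where
\[
\widehat A(y)=R\,P(z).
\]

This map is defined almost everywhere and has countably many branches, all onto.
Every matrix $\widehat A(y)$ ends with the factor $W$. Since $W$ is positive, the
norms of the columns of any product of such matrices are within a constant factor
of each other. Hence the Jacobian of each inverse branch of each iterate varies by
at most a factor $\beta$, which depends only on $W$. Moreover, $W$ strictly
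contracts the Hilbert projective metric, so the cylinders shrink to points.

By R\'enyi's theorem on full-branch maps with bounded distortion
\cite{Ren57,Sch00}, the return map has an ergodic invariant probability measure
$\widehat\nu$ whose density lies between $1/\beta$ and $\beta$. The constant
$\beta$ depends on neither $\eta$ nor $Q$. In particular, the
$\widehat\nu$-probability that $R$ is not round is at most $\beta\eta$.

Conditioned on $R$, the point $z$ has density at most
\[
\Theta_R=\beta^2\Big(\frac{\max_k|Re_k|}{\min_k|Re_k|}\Big)^N .
\]
Since $\mcR$ is finite, Proposition~\ref{prop:brun} shows that the return time has
a finite mean $\bar\tau$. Spreading $\widehat\nu$ along the excursions and
normalizing, we obtain an ergodic, absolutely continuous invariant probability
measure $\nu$ for the algorithm. Its density is positive on $\Delta_W$. Each
$\Delta_{WR}$ is mapped onto $\Delta$, so $\nu$ is equivalent to $\Leb$.

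\emph{The exponents.}
By the tail estimate of Proposition~\ref{prop:brun}, the expectation of
$\log\|P(z)\|$ conditioned on $R$ is at most
\[
\int_0^\infty\min\big(1,C\Theta_Re^{-ct}\big)\,dt\leq C(1+\log\Theta_R).
\]
This is at most $C_\eta$ if $R$ is round, and at most $C\log Q$ in all cases. By
\eqref{eq:sub},
\[
\|\widehat A(y)\|\leq\|R\|\,\|P(z)\|,\qquad
D(y,\widehat A(y))\leq D(y,R)\,\|P(z)\|.
\]
We use \eqref{eq:round} when $R$ is round, and $D(y,R)\leq\|R\|\leq Q^C$ otherwise.
This gives
\begin{align*}
\int\log\|\widehat A(y)\|\,d\widehat\nu(y)&\leq(1+C\eta)\log Q+C_\eta,\\
\int\log D(y,\widehat A(y))\,d\widehat\nu(y)
&\leq-\Big(\frac1d-C\eta\Big)\log Q+C_\eta .
\end{align*}
At the $n$-th return, the product of the matrices of the algorithm is
$W\widehat A_n(y)W^{-1}$, where $\widehat A_n$ is the corresponding product for the
return map. By the subadditive ergodic theorem for the return map, the two
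integrals above are therefore upper bounds for $\bar\tau\lambda_1$ and
$\bar\tau\g$ respectively, where $\g$ is the limit in \eqref{eq:kingman}. Choosing
$\eta$ small and then $Q$ large, we obtain
\[
\lambda_2\leq\gamma<-\Big(\frac1d-\varepsilon\Big)\lambda_1<0 .
\]
Finally, for almost every $x$, all large $n$ and every column $v$ of $A_n(x)$,
\[
\dist(v,\bbR x)\leq D(x,A_n(x))\leq\|A_n(x)\|^{-1/d+\varepsilon}
\leq|v|^{-1/d+\varepsilon}. \qedhere
\]
\end{proof}

\subsection{Dynamical consequences}

\begin{proof}[Proof of Corollary~\ref{coro:coding}]
Take the algorithm just constructed. Let $R$ be round, and let $x$ be the Perron
eigenvector of the positive matrix $WR$. Then $W^{-1}x$ is a positive multiple of
$Rx$, so for large $Q$
\[
D(x,WR)\leq\|W\|\,KQ^{-1/d}<1 .
\]
By \eqref{eq:sub} and Remark~\ref{rema:pisot}, $WR$ is Pisot irreducible. Hence
Theorem~\ref{theo:BST} applies. The substitutions $\sigma_M$ form a finite set $S$,
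and $A_k$ is again a complete finite algorithm.

This covers almost every translation vector with nonnegative entries of sum at most
$1$. Any $t\in[0,1)^d$ is sent to such a vector by one of $d!$ automorphisms of
$\bbT^d$: sort its entries, and take the smallest entry followed by the successive
differences. Automorphisms preserve null sets and bounded natural codings, so the
corollary follows.
\end{proof}

Primitive products of Arnoux--Rauzy matrices are Pisot in every dimension
\cite{AD15}. The algorithm of Theorem~\ref{theo:every} has an analogous property,
while being defined on the whole simplex.

\begin{coro}
For the algorithm of Theorem~\ref{theo:every}, every ergodic invariant probability
measure that gives no mass to rational hyperplanes satisfies the Pisot condition.
If $x$ has rationally independent entries and period $p$, then $A_p(x)$ is Pisot
irreducible.
\end{coro}

\begin{proof}
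The functions $\log D(x,A_n(x))$ are uniformly bounded above and tend to $-\infty$
almost everywhere. By Fatou's lemma their integrals are eventually negative, so
$\gamma<0$ by \eqref{eq:kingman}. For a periodic point we have
$A_{np}(x)=A_p(x)^n$, and Remark~\ref{rema:pisot} applies.
\end{proof}

It remains open whether substitutions can be attached to this algorithm so as to
code every minimal translation of $\bbT^d$.

\appendix
\section{Proof of Lemma~\ref{lemm:cut}}
\label{app:cut}

\begin{proof}
To \emph{split} $M\in\mcM$ along two columns $u$ and $v$ is to replace $M$ by the
two matrices in which $u$, respectively $v$, is replaced by $u+v$. Their simplices
tile $\Delta_M$. The \emph{values} of $M$ are the integers $\ell(Me_k)$. We call
$M$ \emph{finished} if its values are all nonnegative or all nonpositive.

Let $M$ be unfinished, and let $h$ be the largest modulus of its values. We
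describe a \emph{phase}, made of finitely many splittings, after which each
resulting matrix $M'$ has one of the following properties:
\begin{itemize}
\item $M'$ is finished, and $\|M'\|\leq(4h)^N\|M\|$;
\item the largest modulus $h'$ of its values satisfies $1\leq h'\leq h/2$, and
$\|M'\|\leq(4h/h')^N\|M\|$.
\end{itemize}

As long as one value exceeds $h/2$ and another is below $-h/2$, split along the two
corresponding columns. The new value has modulus less than $h/2$. So this happens
at most $N$ times in succession, and it multiplies the norm by at most $2^N$.
Consider one of the resulting matrices. Replacing $\ell$ by $-\ell$ if necessary,
we may assume that its values lie in $[-h/2,h]$.

If no value is negative, the matrix is finished. Otherwise let $v$ be a column with
least value $-b$, so that $1\leq b\leq h/2$, and perform the following \emph{pass}.
As long as $v$ is present and some column $u$ has value greater than $b$, split
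along $u$ and $v$. All the values created are positive and at most $h$. Each column
receives $v$ at most $h/b$ times, so the pass multiplies the norm by at most
$1+h/b\leq2h/b$.

If $v$ is still present at the end of the pass, all the values lie in $[-b,b]$, and
the phase ends with $h'=b$. If $v$ has been replaced, there is one negative value
fewer. Then either the matrix is finished, or we start a new pass, in which $b$ is
no larger than before. There are at most $N$ passes, and the two stated bounds
follow.

Start from the identity, and repeat phases until all the matrices are finished. Each
final matrix results from at most $1+\log_2H$ phases. The factors $h/h'$ telescope,
so its norm is at most $4^{N(1+\log_2H)}H^N=(4H^3)^N\leq H^{5N}$.
\end{proof}

\begin{thebibliography}{FIKO96}
\small

\bibitem[AD15]{AD15}
A.~Avila and V.~Delecroix, \emph{Some monoids of Pisot matrices},
arXiv:1506.03692.

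\bibitem[AR91]{AR91}
P.~Arnoux and G.~Rauzy, \emph{Repr\'esentation g\'eom\'etrique de suites de
complexit\'e $2n+1$}, Bull. Soc. Math. France \textbf{119} (1991), 199--215.

\bibitem[BG01]{BG01}
A.~Broise-Alamichel and Y.~Guivarc'h, \emph{Exposants caract\'eristiques de
l'algorithme de Jacobi--Perron et de la transformation associ\'ee}, Ann. Inst.
Fourier \textbf{51} (2001), 565--686.

\bibitem[BJS12]{BJS12}
V.~Berth\'e, T.~Jolivet and A.~Siegel, \emph{Substitutive Arnoux--Rauzy sequences
have pure discrete spectrum}, Unif. Distrib. Theory \textbf{7} (2012), 173--197;
arXiv:1108.5574.

\bibitem[Bre81]{Bre81}
A.~J. Brentjes, \emph{Multi-dimensional continued fraction algorithms},
Mathematisch Centrum, Amsterdam, 1981.

\bibitem[BST19]{BST19}
V.~Berth\'e, W.~Steiner and J.~M. Thuswaldner, \emph{Geometry, dynamics, and
arithmetic of $S$-adic shifts}, Ann. Inst. Fourier \textbf{69} (2019), 1347--1409.

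\bibitem[BST21]{BST21}
V.~Berth\'e, W.~Steiner and J.~M. Thuswaldner, \emph{On the second Lyapunov
exponent of some multidimensional continued fraction algorithms}, Math. Comp.
\textbf{90} (2021), 883--905.

\bibitem[BST23]{BST23}
V.~Berth\'e, W.~Steiner and J.~M. Thuswaldner, \emph{Multidimensional continued
fractions and symbolic codings of toral translations}, J. Eur. Math. Soc.
\textbf{25} (2023), 4997--5057.

\bibitem[DCP85]{DCP85}
C.~De Concini and C.~Procesi, \emph{Complete symmetric varieties II. Intersection
theory}, Adv. Stud. Pure Math. \textbf{6} (1985), 481--513.

\bibitem[FBA99]{FBA99}
H.~R.~P. Ferguson, D.~H. Bailey and S.~Arno, \emph{Analysis of PSLQ, an integer
relation finding algorithm}, Math. Comp. \textbf{68} (1999), 351--369.

\bibitem[FF79]{FF79}
H.~R.~P. Ferguson and R.~W. Forcade, \emph{Generalization of the Euclidean
algorithm for real numbers to all dimensions higher than two}, Bull. Amer. Math.
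Soc. (N.S.) \textbf{1} (1979), 912--914.

\bibitem[FIKO96]{FIKO96}
T.~Fujita, S.~Ito, M.~Keane and M.~Ohtsuki, \emph{On almost everywhere exponential
convergence of the modified Jacobi--Perron algorithm: a corrected proof}, Ergodic
Theory Dynam. Systems \textbf{16} (1996), 1345--1352.

\bibitem[Ful93]{Ful93}
W.~Fulton, \emph{Introduction to toric varieties}, Princeton University Press,
1993.

\bibitem[Gra92]{Gra92}
D.~J. Grabiner, \emph{Farey nets and multidimensional continued fractions},
Monatsh. Math. \textbf{114} (1992).

\bibitem[Har02]{Har02}
D.~M. Hardcastle, \emph{The three-dimensional Gauss algorithm is strongly
convergent almost everywhere}, Experiment. Math. \textbf{11} (2002), 131--141.

\bibitem[HJLS89]{HJLS89}
J.~H{\aa}stad, B.~Just, J.~C. Lagarias and C.-P. Schnorr, \emph{Polynomial time
algorithms for finding integer relations among real numbers}, SIAM J. Comput.
\textbf{18} (1989), 859--881.

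\bibitem[Lag93]{Lag93}
J.~C. Lagarias, \emph{The quality of the Diophantine approximations found by the
Jacobi--Perron algorithm and related algorithms}, Monatsh. Math. \textbf{115}
(1993), 299--328.

\bibitem[Lag94]{Lag94}
J.~C. Lagarias, \emph{Geodesic multidimensional continued fractions}, Proc. London
Math. Soc. \textbf{69} (1994), 464--488.

\bibitem[PFN20]{PFN20}
N.~Pytheas Fogg and C.~No\^us, \emph{Symbolic coding of linear complexity for
generic translations of the torus, using continued fractions}, arXiv:2005.12229.

\bibitem[Rau82]{Rau82}
G.~Rauzy, \emph{Nombres alg\'ebriques et substitutions}, Bull. Soc. Math. France
\textbf{110} (1982), 147--178.

\bibitem[R\'en57]{Ren57}
A.~R\'enyi, \emph{Representations for real numbers and their ergodic properties},
Acta Math. Acad. Sci. Hungar. \textbf{8} (1957), 477--493.

\bibitem[Sch00]{Sch00}
F.~Schweiger, \emph{Multidimensional continued fractions}, Oxford University Press,
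2000.

\end{thebibliography}
\end{document}
```

Typesetting note: in the proof of Theorem 1.2, `\g` stands for `\gamma`; add `\newcommand{\g}{\gamma}` to the preamble.
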